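\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\newcommand\PGL{\mathrm{PGL}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\As{\mathrm{As}}
\newcommand\Ad{\mathrm{Ad}}
\newcommand\Ig{\mathrm{Ig}}
\newcommand\Fl{\mathrm{Fl}}
\newcommand\HT{\pi_{\mathrm{HT}}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\A{\mathbb{A}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\T{\mathbb{T}}
\newcommand\m{\mathfrak{m}}
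\newcommand\Hh{\mathfrak{H}}
\newcommand\Qb{\breve{\mathbb{Q}}_p}
\newcommand\OO{\mathcal{O}}
\newcommand\M{\mathcal{M}}
\newcommand\Ei{\mathcal{E}}
\newcommand\ee{\mathbf{e}}
\newcommand\adeg{\widehat{\deg}}

\begin{document}
\title{Heights of Hirzebruch-Zagier cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

We prove a formula of Gross-Zagier type for Hirzebruch-Zagier cycles on compact quaternionic Shimura threefolds. It expresses heights of these cycles by the central derivative of a twisted triple product $L$-function, and it allows arbitrary ramification. As a consequence, a simple zero of the $L$-function produces a cycle of infinite order in the Chow group.

Triple intersections of special divisors on a Shimura surface of orthogonal type are Fourier coefficients of the derivative of an Eisenstein series of genus three. At a prime of good reduction this is due to Gross and Keating \cite{GK} in the split case, and to Kudla and Rapoport \cite{KR} and Terstiege \cite{T} in the inert case. Li and Zhang \cite{LZ} have extended it to all dimensions. In Kudla's program \cite{Ku}, such identities are steps towards height formulas for derivatives of $L$-functions. In genus three the expected formula concerns triple products. For a product of three Shimura curves it was conjectured by Gross and Kudla \cite{GKu}, and Yuan, Zhang and Zhang \cite{YZZ2} have treated it under restrictions on the ramification. Li and Liu \cite{LL} proved a formula of the same kind for unitary groups, also under local hypotheses.

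For \emph{twisted} triple products, which belong to Hilbert modular forms over a quadratic or cubic field, the central value was determined by Ichino \cite{I}. Liu \cite{Liu} and Liu and Tian \cite{LT} used the corresponding Hirzebruch-Zagier cycles to bound Selmer groups. As far as we know, no formula for the height of these cycles has been proved. The threefold is then not a product of curves, and it has bad reduction at the primes which ramify in the field.

\medskip
Here is the precise setting. Let $E$ be a totally real \'etale $\Q$-algebra of degree $3$, the product of $c$ fields. Let $B$ be an indefinite quaternion algebra over $\Q$ such that $B_E=B\otimes E$ is a product of division algebras. We write $Q$ for the reduced norm and put
\[
H=B^\times/\Q^\times\ \subset\ G=B_E^\times/E^\times ,
\]
viewed as groups over $\Q$. A neat compact open subgroup $K\subset G(\A_f)$ gives a projective Shimura threefold $Y=Y_K$ over $\Q$ and a Shimura curve $i:X=X_{K\cap H(\A_f)}\to Y$. The \emph{Hirzebruch-Zagier cycle} is
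\[
\Delta=\Delta_K=\frac{4}{\deg\Omega^1_X}\, i_*[X].
\]

Let $\Pi$ be a cuspidal representation of $\PGL_2(\A_E)$ of weight $(2,2,2)$ which has a Jacquet-Langlands transfer $\Pi^B$ to $G$. Let $L(s,\Pi,\As)$ be its twisted triple product $L$-function. It has degree $8$ and center $1/2$. Let $S$ be a finite set of primes containing $2$ and all primes at which $E$, $B$ or $\Pi$ ramifies. The Hecke algebra $\T=\Z[T_{\mathfrak p};\ \mathfrak p\nmid S]$ acts on $\Pi$ by a character $\lambda$, with kernel $\m$.

Additive groups carry the measures which are self-dual for the standard character $\psi$ of $\A/\Q$, composed with the (reduced) trace. Multiplicative groups carry the measures $da/|a|$ and $dx/|Q(x)|^2$, and quotients carry the quotient measures. The representation $\Pi$ is tempered \cite{Bl}, so for $f_p\in C_c^\infty(G(\Q_p))$ the integral
\[
\alpha_p(f_p)=\int_{H(\Q_p)}\tr\big(\Pi^B_p(h)\,\Pi^B_p(f_p)\big)\,dh
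\]
converges absolutely.

After the choice of a basis of $E$, an element $x\in B_E$ is a triple of elements of $B$. Its \emph{fundamental matrix} $T(x)$ is the matrix of $Q$ on this triple. An element of $G(\Q_p)$ is called \emph{regular} if its lifts have nonsingular fundamental matrix. The regular elements form an open set whose complement has measure zero. We consider functions
\[
f=\bigotimes_{p\in S}f_p\otimes 1_{K^S},\qquad \text{each $f_p$ supported on regular elements},
\]
where $K^S$ is the standard maximal compact subgroup. If $f$ is bi-invariant under $K$, it acts on cycles on $Y_K$ as a Hecke correspondence. We denote by $\langle\, ,\rangle$ Beilinson's height pairing (see section 1), extended $\C$-bilinearly.

\begin{The}\label{main}
Suppose that $L(\frac12,\Pi,\As)=0$, and let $f$ be as above. There is an element $t_0\in\T\otimes\C$ with $\lambda(t_0)\neq0$ such that, for all multiples $t_1,t_2$ of $t_0$, the height pairing of $t_1f\Delta$ and $t_2\Delta$ is defined, and
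\[
\langle t_1f\Delta,\ t_2\Delta\rangle=\lambda(t_1t_2)\cdot\frac{(2\pi)^8}{2^c\,\zeta^S(2)^2}\cdot
\frac{(L^S)'(\frac12,\Pi,\As)}{L^S(1,\Pi,\Ad)}\cdot\prod_{p\in S}\alpha_p(f_p).
\]
Here the superscript $S$ means that the Euler factors at $S$ and at $\infty$ are omitted.
\end{The}

The right hand side is that of Ichino's formula, with the central value replaced by the central derivative. The following consequence is predicted by the conjecture of Beilinson and Bloch.

\begin{The}\label{chow}
Suppose that $L(s,\Pi,\As)$ has a simple zero at $s=\frac12$ and that $\Hom_{H(\Q_p)}(\Pi_p^B,\C)\neq0$ for all $p$. Then, for all sufficiently small $K_S$, the class of $\Delta_K$ in the localization $\mathrm{CH}^2(Y_K)_\m$ is not zero. In particular, $Y_K$ carries a homologically trivial cycle which has infinite order modulo rational equivalence.
\end{The}

If the sign of the functional equation is $-1$, then exactly one quaternion algebra $B$ satisfies the local conditions, and it is indefinite \cite{Pr}, \cite{Ga}. If $E$ is a field, our compactness assumption therefore excludes only the case $B=M_2(\Q)$. We do not treat noncompact threefolds. Nor do we compute the pairing of a cycle with itself. That would follow from Theorem \ref{main} and multiplicity one if Hecke operators were known to act on height pairings through their action on cohomology. We use no such hypothesis.

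\medskip
The main new ingredient concerns the primes in $S$.

\begin{The}\label{intro3}
Under the assumptions of Theorem \ref{main}, there is $t\in\T\setminus\m$ such that the local height of $t_1f\Delta$ and $t_2\Delta$ vanishes at each $p\in S$, for all multiples $t_1,t_2$ of $t$.
\end{The}

The proof uses no regular model. The Hodge-Tate period map sends $\Delta$ to the diagonal of $(\mathbb P^1)^3$, and regular elements move the diagonal off itself (section 2). So it suffices to show that $t\Delta$ is homologous to zero \emph{in the preimage of a neighbourhood of the diagonal}. Over the supersingular points of the diagonal, the obstruction is a period on a definite quaternion algebra, and this vanishes together with $L(\frac12,\Pi,\As)$. Over the ordinary points it lies in the weight two part of $H^2$ of an Igusa variety, which we control in section 3. The two parts are combined in section 4.

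In section 5 we express the other local heights by triple intersections on a Shimura surface. In section 6 we compare them with the Eisenstein series and prove Theorems \ref{main} and \ref{chow}. The use of this Eisenstein series goes back to \cite{GKu}. Test functions with regular support are taken from \cite{YZZ2}, and the use of auxiliary Hecke operators follows \cite{LL}.

\tableofcontents

\section{Hirzebruch-Zagier cycles and the height pairing}

In this section we fix notation and recall the definition of the height pairing. Throughout the paper we assume that $L(\frac12,\Pi,\As)=0$. This enters the geometry through the following consequence of \cite[Theorem 1.1]{I}.
\begin{itemize}
\item[(P)] Let $B'$ be any quaternion algebra over $\Q$, with associated groups $H'\subset G'$. Then every form in the transfer of $\Pi$ to $G'$ has integral zero over $H'(\Q)\backslash H'(\A)$.
\end{itemize}

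Fix a maximal order $\OO_B$. The correspondence attached to $f$ has multiplicity $f(g_1^{-1}g_2)$ at the pair $([y,g_1],[y,g_2])$, and $fZ=\mathrm{pr}_{1*}(f\cdot\mathrm{pr}_2^*Z)$. The cycles $\Delta_K$ are compatible with push-forward, so the pairing in Theorem \ref{main} does not change if we shrink $K_S$. We take for $K_p$, $p\in S$, a principal congruence subgroup of high level for $\OO_B\otimes\OO_E$. As $|S|\geq2$, the group $K^p$ is then neat for every $p$. Averaging $f_p$ on the right over $\OO_{B,p}^\times$ changes neither $f\Delta$ nor $\alpha_p(f_p)$. So we assume that $f_p$ is right invariant under this group.

A geometric point of $Y$ is an abelian sixfold $A$ up to isogeny, with an action of $B_E$ and a level structure $\eta$ taken modulo $K$ and the center. The curve $X$ parametrizes abelian surfaces with an action of $B$, and $i(A)=A\otimes E$. Adding a polarization and refining the level gives a moduli scheme of PEL type which is a finite \'etale Galois cover of $Y$. The same holds for the integral moduli problems used below. Arguments involving the universal abelian scheme are understood to take place on such covers. The integral PEL schemes are proper, because $B_E$ cannot act on the character group of the torus of a degenerate fibre. For $p\notin S$ we obtain a smooth projective model $\mathcal Y$ of $Y$ over $\Z_{(p)}$.

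For a prime $q\notin S$ which splits completely in $E$, put
\[
\tau_q=\prod_{\mathfrak q\mid q}\big(T_{\mathfrak q}^2-(q+1)^2\big)\in\T\setminus\m .
\]
By Matsushima's formula, a representation which occurs in the cohomology of $Y$ in even degree is one-dimensional on some factor of $G$. Hence $\tau_q$ annihilates the geometric cohomology in even degrees, whatever $K_S$ is.

We now recall the height pairing from \cite[sections 2--4]{Be}, see also \cite[Appendix B]{LL}. Let $Z_1,Z_2$ be homologically trivial $1$-cycles on $Y$ with disjoint supports. Let $\Qb$ be the completed maximal unramified extension of $\Q_p$, and let $\ell\ne p$. Suppose that both cycles have class zero in the absolute cohomology group $H^4(Y_{\Qb},\Q_\ell(2))$. Then the class of $Z_1$ with supports is the boundary of some $\beta\in H^3((Y-|Z_1|)_{\Qb},\Q_\ell(2))$. For a proper curve over $\Qb$ there is a trace map from $H^3(\,\cdot\,,\Q_\ell(2))$ to $H^1(\Qb,\Q_\ell(1))=\Q_\ell$, which we write as an integral. One defines
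\[
\langle Z_1,Z_2\rangle_p=\log p\cdot\int_{Z_2}\beta .
\]
Elements of $\T$ are self-adjoint for this pairing. For $p\notin S$ the condition on the classes is automatic, and the integral is the intersection number on $\mathcal Y$ of any two extensions of the cycles. This also fixes the sign. For $p\in S$ we use one fixed prime $\ell\notin S$. Finally,
\[
\langle Z_1,Z_2\rangle_\infty=\frac12\int_{Z_1(\C)}g,
\]
where $g$ is a Green form of logarithmic type with $dd^cg+\delta_{Z_2}=0$. The sum $\langle Z_1,Z_2\rangle$ over all places depends only on the rational equivalence classes. In our case the terms with $p\in S$ will vanish, so that the sum is a complex number.

\section{The period map and the local intersection problem}

In this section we reduce Theorem \ref{intro3} to a statement about the single cycle $\Delta$. Until the end of section 4 we fix $p\in S$.

Let $P$ be the conic attached to $B$, and embed it in $\Fl=\mathrm{Res}_{E/\Q}P_E$. Geometrically, this is the diagonal in $(\mathbb P^1)^3$. We let $G$ act on $\Fl$ from the right. The subgroup $H$ preserves $P$.

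\begin{Lem}\label{reg}
An element $x\in G(\Q_p)$ is regular if and only if $Px\cap P=\emptyset$.
\end{Lem}
\begin{proof}
Over an algebraic closure write $x=(x_1,x_2,x_3)$ with $x_j\in\GL_2$. The isotropic lines in $(M_2,\det)$ correspond to the pairs $(z,z')\in\mathbb P^1\times\mathbb P^1$, and $x_j$ is perpendicular to such a line exactly if $zx_j=z'$. So $Px$ meets $P$ if and only if the orthogonal complement of the $x_j$ contains a nonzero isotropic vector. This is equivalent to $\det T(x)=0$.
\end{proof}

We regard all varieties as adic spaces over $\Qb$. Let $X_\infty\to Y_\infty$ be the limits, as diamonds, over all levels at $p$. The Hodge-Tate filtration defines a proper $G(\Q_p)$-equivariant map
\[
\HT:Y_\infty\longrightarrow\Fl ,
\]
which is invariant under Hecke correspondences prime to $p$ and sends $X_\infty$ to $P$, see \cite{CS}. Put $\Omega=P-P(\Q_p)$. If $B$ ramifies at $p$, then $\Omega=P$.

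Let $B'$ be the definite quaternion algebra whose invariants differ from those of $B$ at $p$ and $\infty$. With its groups $H'\subset G'$ we form the profinite sets
\[
\mathcal S_H=H'(\Q)\backslash H'(\A_f)/(K^p\cap H(\A_f^p))\ \longrightarrow\ \mathcal S=G'(\Q)\backslash G'(\A_f)/K^p .
\]
The next lemma is a form of the uniformization theorem of \cite{RZ}. See \cite[section 4]{CS} and, for ramified data, \cite{DHKZ}. We recall the argument, since we allow every $p$.

\begin{Lem}\label{fibre}
The fibre of $X_\infty\to Y_\infty$ over a geometric point of $\Omega$ is $\mathcal S_H\to\mathcal S$, compatibly with the Hecke action prime to $p$.
\end{Lem}
\begin{proof}
Let $C$ be complete and algebraically closed. By \cite[Theorem B]{SW}, a point $z\in\Omega(C)$ is the Hodge-Tate filtration of a $p$-divisible group $\mathcal X$ over $\OO_C$ with $B$-action up to isogeny. Its special fibre is isoclinic, since $z$ is not rational. By \cite[Theorem 5.1.4]{SW}, the reduction of $\mathcal X$ modulo $p$ is isogenous to $A_0[p^\infty]$, where $A_0$ is a supersingular abelian surface over $\overline\F_p$ with $B$-action. The algebra of $B$-linear endomorphisms of $A_0$ is $B'$.

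A point of the fibre is an abelian scheme $A$ over $\OO_C$ with $B_E$-action, a level structure prime to $p$ and a $B_E$-linear quasi-isogeny $A[p^\infty]\to\mathcal X\otimes E$, modulo the center. By the theorem of Serre and Tate it is equivalent to give these data over $\OO_C/p$. The formal lift is algebraic, because the compatible quasi-polarizations of $A[p^\infty]$ modulo $p$ are multiples of one another by $E_p^\times$, and so all of them lift. Modulo $p$, the abelian scheme $A$ is $B_E$-linearly isogenous to $A_0\otimes E$. A choice of isogeny turns the data into an element of $G'(\A_f)/K^p$, and two choices differ by $G'(\Q)$.

The same construction over the ring of continuous $\OO_C$-valued functions on a profinite set gives a map from $\mathcal S$ to the fibre. It is bijective on geometric points, hence an isomorphism \cite[Lemma 11.11]{Sch}. The argument for $X_\infty$ is the same.
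\end{proof}

Let $\mathcal U\subset\Fl$ be a quasi-compact open subset which contains $P$ and is stable under $K_p$. Then $Y_{\mathcal U}=\HT^{-1}(\mathcal U)/K_p$ is a quasi-compact open subspace of $Y$. It contains $\Delta$ and is stable under $\T$. Its cohomology groups with coefficients in $\Z_\ell$ are finitely generated, by the finiteness theorem of \cite[section 6.1]{Hu}.

\begin{The}\label{tube}
There is $t\in\T\setminus\m$ such that $\int_{t\Delta}\beta=0$ for all $\beta\in H^3(Y_{\mathcal U},\Q_\ell(2))$.
\end{The}

We postpone the proof to section 4. The following corollary contains Theorem \ref{intro3}.

\begin{Cor}\label{bad}
There is $t_p\in\T\setminus\m$ with the following property. If $f'$ is a Hecke operator of level $K$ whose $p$-component is supported in $\supp f_p$, and if $t_1,t_2$ are multiples of $t_p$, then $t_1f'\Delta$ and $t_2\Delta$ are disjoint, and their local height at $p$ is defined and equal to zero.
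\end{Cor}
\begin{proof}
The union of the sets $Px^{\pm1}$ with $x\in\supp f_p$ is closed and stable under $K_p$. By Lemma \ref{reg} it does not meet $P$. So we can choose $\mathcal U$ disjoint from it. Then $t_2\Delta$ lies in $Y_{\mathcal U}$, and $t_1f'\Delta$ lies outside. Let $t_p$ be given by Theorem \ref{tube}. Applying the theorem to classes restricted from $Y$, and using duality, we see that $t_p\Delta$ has class zero in $H^4(Y_{\Qb},\Q_\ell(2))$. Hence the local height is defined. The class $\beta$ which computes it is defined on $Y_{\mathcal U}$, so its integral over $t_2\Delta$ vanishes.
\end{proof}

\section{On the structure of the ordinary fibres}

In this section we assume that $B$ splits at $p$. Let $\infty\in P(\Q_p)$ be the point fixed by the upper triangular subgroup $\mathsf B\subset\PGL_2(E_p)$. The fibre $F=\HT^{-1}(\infty)$ consists of abelian varieties with ordinary reduction. We study the smooth representations of $\mathsf B$
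\[
V^i=\varinjlim_{U\subset\mathsf B}H^i\big((F/U)_{\C_p},\Q_\ell\big),
\]
where $U$ runs over the compact open subgroups. We fix one of the operators $\tau=\tau_q$.

Let $K_m$ be the image of the group of matrices in $\GL_2(\OO_{E,p})$ which are upper triangular with equal diagonal entries modulo $p^m$, and put $U_m=K_m\cap\mathsf B$. Let $u$ be that one of the elements $\diag(p,1)^{\pm1}$ which induces a map from $F/U_m$ to itself.

\begin{Pro}\label{ord}
The unipotent radical of $\mathsf B$ acts trivially on $V^i$, and $V^i$ is a union of finite-dimensional subspaces stable under $\mathsf B$ and $\T$. For $i=2,3$, the operator $\tau$ is locally nilpotent on the generalized eigenspaces of $u$ with eigenvalues $1$, $p$ and $p^{-1}$.
\end{Pro}

We first translate this into a statement in characteristic $p$. By Serre-Tate theory, the ordinary locus of the moduli problem with $\OO_B\otimes\OO_E$-action is smooth of relative dimension $3$, also if $p$ ramifies in $E$. On it, the Tate module of the \'etale part and the cocharacter module of the multiplicative part of $A[p^\infty]$ give, by Morita equivalence, two local systems of rank one over $\OO_{E,p}$. Let $\Ig_m$ be the finite \'etale cover of the special fibre which parametrizes isomorphisms between them modulo $p^m$. It is a smooth threefold over $\F_p$.

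After a choice of roots of unity, the generic fibre of the formal lift of $\Ig_m$ is a quasi-compact open subspace of $(F/U_m)_{\C_p}$ with the same points of rank one. Hence (\cite[section 4.4]{CS} and local acyclicity of smooth morphisms)
\[
(V^i)^{U_m}=H^i(\Ig_m):=H^i(\Ig_{m,\overline\F_p},\Q_\ell).
\]
The map $u$ divides $A$ by the connected part of $A[p]$. It therefore lifts the Frobenius of $\Ig_m$. We write $H^i(\Ig_m)[p]$ for the generalized eigenspace of Frobenius with eigenvalue $p$.

\begin{Lem}\label{isog}
Let $A$ be a point of the moduli problem over an algebraically closed field $k$ of characteristic $p$. If $A$ is isogenous to an abelian variety defined over $\overline\F_p$, then $A$ is defined over a subfield of transcendence degree at most $1$.
\end{Lem}
\begin{proof}
Let $\mathfrak p\mid p$ have degree $d$ and residue degree $r$. By Morita equivalence, the $\mathfrak p$-part of the Dieudonn\'e module consists of lattices $M_j$, $j\in\Z/r$, of rank two over a discrete valuation ring with residue field $k$. Frobenius maps $M_j$ into $M_{j+1}$, and the colengths add up to $d$. Using Frobenius to move all lattices into one plane, we get a walk of length at most $d$ in a Bruhat-Tits tree. It leads from a vertex $v$ to $\phi v$, where $\phi$ is the inverse of the $r$-th power of Frobenius.

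The set of points with minimal displacement under $\phi$ is contained in the subtree defined over $\overline\F_p$. Indeed, it is the apartment of the slope decomposition if the slopes are distinct. Otherwise it is fixed by a power of $\phi$, which acts as a power of the Frobenius of $k$ in a constant basis.

The geodesic from $v$ to $\phi v$ consists of a segment from $v$ to this set, a segment inside it, and the image of the first segment under $\phi$. Every other edge of the walk is traversed at least twice. So the walk is obtained from constant data by choosing successively at most $d/2$ edges, and each choice is a point of $\mathbb P^1(k)$. Summing over $\mathfrak p$, we find that the transcendence degree is at most $3/2$.
\end{proof}

The next proof uses the method of Chai \cite{Ch}.

\begin{Lem}\label{H1}
The operator $\tau$ annihilates $H^1(\Ig_m)[p]$.
\end{Lem}
\begin{proof}
Compactify $\Ig_m$ by normalizing the proper moduli space in it. The first cohomology of the smooth locus of a normal proper variety equals $IH^1$, and is pure of weight one. Hence the residue map embeds $H^1(\Ig_m)[p]$ into the space of functions on the set of geometric boundary divisors. Let $\mathfrak B$ be the inverse limit of these finite sets over all levels at $q$. The group $G(\Q_q)=\PGL_2(\Q_q)^3$ acts on $\mathfrak B$, and $K_q$ has finitely many orbits.

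The stabilizer in $K_q$ of $b\in\mathfrak B$ is the geometric $q$-adic monodromy group of a boundary divisor. Its Lie algebra $\mathfrak g_b\subset\mathfrak{sl}_2^3$ is semisimple \cite{De}. If it were zero, the generic abelian variety on the divisor would be isogenous to a constant one \cite{Gr}. This contradicts Lemma \ref{isog}, as the divisor has dimension two. So $\mathfrak g_b$ is a nonempty product of diagonally embedded copies of $\mathfrak{sl}_2$. Its normalizer contains the stabilizer of $b$ in $G(\Q_q)$, which is cocompact. This forces $\mathfrak g_b$ to be an ideal.

Thus an open subgroup of one factor $\PGL_2(E_{\mathfrak q})$ fixes $b$. A smaller open subgroup fixes the $G(\Q_q)$-orbit of $b$ pointwise, because this orbit is a finite union of $K_q$-orbits. The kernel of the action on the orbit is normal, so it contains $\mathrm{PSL}_2(E_{\mathfrak q})$. Therefore $T_{\mathfrak q}^2=(q+1)^2$ on the functions on this orbit.
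\end{proof}

The following is a simple instance of the counting of points on Igusa varieties, cf.\ \cite{Sh}. We give a direct proof, which works for ramified $p$.

\begin{Lem}\label{count}
Let $Y_m=Y_{K_mK^p}$ and $\mathsf U=[K_muK_m]$. For $t\in\T$ and all large $n$,
\[
8\sum_i(-1)^i\tr\big(\mathrm{Frob}^nt\mid H^i_c(\Ig_m)\big)=\sum_i(-1)^i\tr\big(\mathsf U^nt\mid H^i(Y_m(\C),\Q)\big).
\]
\end{Lem}
\begin{proof}
We may assume that $t=[K^pgK^p]$. We have $\mathsf U^n=[K_mu^nK_m]$. Let $\Hh^\pm=\C-\R$. A fixed point of $\mathsf U^nt$ on $Y_m(\C)$ is a $G(\Q)$-conjugacy class of triples
\[
(\gamma,y,h)\in G(\Q)\times(\Hh^\pm)^3\times G(\A_f)/K_mK^p,\qquad
\gamma y=y,\quad h^{-1}\gamma h\in K_mu^nK_m\cdot K^pgK^p .
\]
For each $\mathfrak p\mid p$, the element $k=h_p^{-1}\gamma h_p$ has two fixed points on $\mathbb P^1(E_{\mathfrak p})$, and exactly one of them is in the $K_m$-orbit of $\infty$. In particular no component of $\gamma$ is trivial. So the fixed points on $Y_m(\C)$ are nondegenerate CM points, and the right hand side of the formula is their number.

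Complex conjugation of the coordinates of $y$ groups the fixed points into families of eight. A lift of $\gamma$ acts on the corresponding abelian varieties $A$. Conjugating the $j$-th coordinate replaces its eigenvalue on the $j$-th component of $\Lie A$ by its other eigenvalue. Identify $\C$ with $\C_p$. The Hodge-Tate filtration is $\Lie A\subset V_pA\otimes\C_p$, so the periods of the members of a family are the eight fixed points of $k$ on $\Fl$. They lie in distinct $K_m$-orbits, and exactly one lies in the orbit of $\infty$.

Thus one eighth of the fixed points lie in $F/U_m$. Since $\mathsf B\cap K_mu^nK_m=U_mu^nU_m$, they are precisely the fixed points of $u^nt$ on $F/U_m$. The differential of $u$ vanishes modulo $p$. By Hensel's lemma these points reduce bijectively to the fixed points of $\mathrm{Frob}^nt$ on $\Ig_m$. Fujiwara's trace formula \cite{Fu} now gives the claim.
\end{proof}

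\begin{proof}[Proof of Proposition \ref{ord}]
The element $u$ acts bijectively on $(V^i)^{U_m}$, and the conjugates of the $U_m$ under the powers of $u$ form a basis of neighbourhoods of $1$ in $\mathsf B$. Hence $V^i=\bigcup_mH^i(\Ig_m)$, and the unipotent radical acts trivially.

The weights of $H^i(\Ig_m)$ lie between $i$ and $2i$ \cite{De}. So the only eigenspace to be considered is $H^2(\Ig_m)[p]$, and the eigenvalue $p$ occurs only in degrees $1$ and $2$. By Lemma \ref{count} and Poincar\'e duality, the virtual $\T$-module
\[
8\,\big(H^2(\Ig_m)[p]-H^1(\Ig_m)[p]\big)
\]
is the part of $\sum_i(-1)^iH^i(Y_m)$ on which $\mathsf U$ has eigenvalue $p^2$. Consequently, each system of Hecke eigenvalues in $H^2(\Ig_m)[p]$ occurs in $H^1(\Ig_m)[p]$ or in the even cohomology of $Y_m$. In both cases it vanishes on $\tau$.
\end{proof}

\section{Calculation of local heights at the ramified primes}

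In this section we prove Theorem \ref{tube}. Put $M=H^3(Y_{\mathcal U},\Z_\ell(2))$ and $\Lambda=\Z/\ell^n$. The Hecke operators which we construct will not depend on $n$. Let
\[
Z=\HT^{-1}(P),\qquad Z^{\rm ord}=\HT^{-1}(P(\Q_p)).
\]
The group $H(\Q_p)$ acts on these spaces, and this action commutes with $\T$. As $K_p$ is a pro-$p$ group, we may divide the trace maps of the curves in the tower $X_\infty$ by their degrees over $X$. This gives an $H(\Q_p)$-invariant linear form
\[
I:H^3(Z,\Lambda(2))\longrightarrow H^3(X_\infty,\Lambda(2))\longrightarrow\Lambda .
\]
On the image of $M$ it is the reduction of $\int_X$. We first remove the ordinary part of a class.

\begin{Lem}\label{step1}
There is an integer $k$ with the following property. For each $\beta\in M$ there are $j\geq0$ and finitely many $\beta_r\in M$ and $h_r\in H(\Q_p)$ such that, for every $n$, the class
\[
\beta^\flat=\ell^j\tau^k\beta-\sum_r(h_r-1)\beta_r\in H^3(Z,\Lambda(2))
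\]
restricts to zero on $Z^{\rm ord}$.
\end{Lem}
\begin{proof}
We may assume that $B$ splits at $p$. Consider the smooth representation of $H(\Q_p)$
\[
\mathcal V=\varinjlim_{K'_p}H^3\big(\HT^{-1}(P(\Q_p)K'_p)/K'_p,\ \Q_\ell(2)\big).
\]
Over $\C_p$, the analogous limit in degree $i$ is induced from the representation $V^i$ of $\mathsf B\cap H(\Q_p)$. The field $\Qb$ has cohomological dimension one. So $\mathcal V$ is an extension of subquotients of the representations induced from $V^2$ and $V^3$. A representation of $\PGL_2(\Q_p)$ induced from a character $\chi$ has a trivial constituent only if $\chi(u)\in\{1,p,p^{-1}\}$. By Proposition \ref{ord}, $\tau$ is therefore nilpotent on every finite-dimensional $\T$-stable subquotient of $\mathcal V$ on which $H(\Q_p)$ acts trivially.

We apply this to the coinvariants of the subrepresentation generated by the image of $M$. We find $k$ such that $\tau^k\beta$ is, in $\mathcal V$, a sum of terms $(h_r-1)\beta_r$ with $\beta_r\in M\otimes\Q_\ell$. This identity holds at some finite level $K'_p$. After multiplication by a power of $\ell$ it holds there with coefficients in $\Z_\ell$.
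\end{proof}

By Lemma \ref{fibre}, the restriction of $R{\HT}_*\Lambda$ to $\Omega$ is a sheaf $\mathcal G$ in degree zero. Its stalks are the spaces $C(\mathcal S,\Lambda)$ of locally constant functions. In the same way $X_\infty$ gives a sheaf $\mathcal G_X$ with stalks $C(\mathcal S_H,\Lambda)$. There is an exact sequence
\begin{equation}\label{seq}
H^3_c(\Omega,\mathcal G(2))\longrightarrow H^3(Z,\Lambda(2))\longrightarrow H^3(Z^{\rm ord},\Lambda(2)).
\end{equation}
Poincar\'e duality for the smooth curve $\Omega$ \cite[section 7.5]{Hu} and duality for $\Qb$ give
\[
\Hom\big(H^3_c(\Omega,\mathcal G_X(2)),\Lambda\big)=\Hom(\mathcal G_X,\Lambda).
\]
So on classes with compact support, $I$ is induced by a map of sheaves $\mu:\mathcal G\to\mathcal G_X\to\Lambda$.

\begin{Lem}\label{haar}
On each stalk, $\mu$ is a multiple of the integral over $\mathcal S_H$, taken with the Haar measure which gives volume one to a pro-$p$ open subgroup of $H'(\Q_p)$.
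\end{Lem}
\begin{proof}
The map $\mathcal G_X\to\Lambda$ is defined for every small level $K'$ of $X$ prime to $p$. Like the trace, it is compatible with push-forward in $K'$ and with the action of $H(\A_f^p)$. For $h\in H(\A_f^p)$ and $\phi\in C_c^\infty(H'(\Q_p),\Lambda)$, let $\mu_h(\phi)$ be its value on the sum of the $H'(\Q)$-translates of $\phi\otimes1_{hK'}$. Such sums span the stalk. The first compatibility shows that $\mu_h$ is independent of $K'$, and the second that it is independent of $h$. Hence it is left invariant under $H'(\Q)$. This group is dense in $H'(\Q_p)$, so $\mu_h$ is a multiple of the Haar measure.
\end{proof}

Let $\mathfrak n_1,\dots,\mathfrak n_e$ be the maximal ideals of $\T$ in the support of the finite module $M/\ell M$, and let $\Sigma$ be the complement of their union.

\begin{Lem}\label{step2}
There is $t'\in\T\setminus\m$, independent of $n$, with the following property. For each $\phi\in C(\mathcal S,\Lambda)$ there is $s\in\Sigma$ such that $\mu(t'as\phi)=0$ for all $a\in\T$.
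\end{Lem}
\begin{proof}
The space of locally constant $\Z_\ell$-valued functions on $\mathcal S$ is the direct sum of its localizations at maximal ideals of $\T$. Only finitely many automorphic representations of $G'$ contribute to each summand. Indeed, the maximal ideal determines the semisimplified reduction of the associated $\ell$-adic Galois representation, and hence its Swan conductors above $p$. By local-global compatibility (see \cite{Bl}) the conductor above $p$ is bounded.

Among the systems of eigenvalues which contribute at some $\mathfrak n_i$, consider those which are not Galois conjugate to $\lambda$. Choose $t'\notin\m$ on which they all vanish. On the remaining eigenspaces the integral over $\mathcal S_H$ is zero. This follows from (P), because the integral is a linear form defined over $\Q$. Now lift $\phi$ to a locally constant function with values in $\Z_\ell$. Choose $s\in\Sigma$ which annihilates, modulo $\ell^n$, its finitely many components outside the $\mathfrak n_i$. Lemma \ref{haar} gives the claim.
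\end{proof}

\begin{proof}[Proof of Theorem \ref{tube}]
Let $\mathcal G_0\subset\mathcal G$ be the subsheaf of those sections $\phi$ for which $\mu(t'a\phi)=0$ for all $a\in\T$. Over a connected \'etale open this condition can be checked in one stalk. By Lemma \ref{step2} we have $\Sigma^{-1}(\mathcal G/\mathcal G_0)=0$. Cohomology with compact support commutes with filtered colimits, so each element of $H^3_c(\Omega,(\mathcal G/\mathcal G_0)(2))$ is annihilated by some $s\in\Sigma$.

Let $\beta\in M$. By \eqref{seq}, the class $\beta^\flat$ of Lemma \ref{step1} comes from $H^3_c(\Omega,\mathcal G(2))$. Hence $s\beta^\flat$ comes from $H^3_c(\Omega,\mathcal G_0(2))$ for some $s\in\Sigma$, and $I(t'as\beta^\flat)=0$ for all $a\in\T$. The element $s$ is invertible on the finite module $M/\ell^nM$. So we can choose $a$ with $as\beta^\flat=\beta^\flat$. Using the invariance of $I$ under $H(\Q_p)$ we obtain
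\[
0=I(t'\beta^\flat)\equiv\ell^j\int_Xt'\tau^k\beta\pmod{\ell^n}.
\]
As $n$ is arbitrary, the operator $t=t'\tau^k$ has the required property.
\end{proof}

\section{Calculation of the remaining local heights}

In this section we place $f$ in a family of Hecke operators $f_a$, and we express the local heights outside $S$ by degrees of special cycles on a surface.

Define a Schwartz function $\varphi=\otimes\varphi_p$ on $B_E\otimes\A_f$ as follows. For $p\notin S$, it is the characteristic function of $\OO_B\otimes\OO_{E,p}$. For $p\in S$, put $\varphi_p(x)=f_p(x)$ if $Q(x)$ has valuation $0$ or $1$ at each place above $p$, and $\varphi_p(x)=0$ otherwise. For $a\in\A_E^\times$ define $f_a=\otimes f_{a,p}$ on $G(\A_f)$ by
\[
f_a(x)=\begin{cases}\varphi(\tilde x)&\text{if $x$ has a lift $\tilde x$ with $Q(\tilde x)\in a_f\widehat\OO_E^\times$},\\ 0&\text{otherwise.}\end{cases}
\]
Then $f$ is a finite sum of functions $f_a$ for which $a$ is a unit outside $S$. Outside $S$, the nonzero $f_a$ are the classical Hecke operators $T(\mathfrak a)$, which form a basis of $\T$. For $\mathfrak p\nmid S$, a uniformizer $\varpi$ at $\mathfrak p$ and $a$ integral at $\mathfrak p$, we have
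\begin{equation}\label{rec}
T_{\mathfrak p}f_a=f_{a\varpi}+N\mathfrak p\cdot f_{a/\varpi}.
\end{equation}
We now define local intersection numbers $D_v(f_a)$. They depend also on $a_\infty$. For fixed $a_S$ and $a_\infty$ we extend them linearly to the operators $tf_a$ with $t\in\T\otimes\C$.

Let $p\notin S$. Let $\mathcal Z_a\to\mathcal Y\times\mathcal Y$ be the scheme of $\OO_B\otimes\OO_E$-linear isogenies $x:A_2\to A_1$ whose reduced norm at $p$ is $a_p$ up to units. We take $x$ modulo $\OO_{E,(p)}^\times$, and we give it the weight $f_a^p(\eta_1^{-1}x\eta_2)$. The part with nonzero weight is finite and unramified over $\mathcal Y\times\mathcal Y$, and its generic fibre is the correspondence $f_a$. If $a_\infty\gg0$, let $D_p(f_a)$ be $\log p$ times the weighted length of its pullback to the integral model of $\Delta\times\Delta$. We will see in a moment that this is finite. If $a_\infty$ is not totally positive, put $D_p(f_a)=0$.

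Let $\Hh$ be the upper half plane. A point of $\Hh\times\Hh$ is a negative plane in $M_2(\R)$. For $x\in M_2(\R)$ let $R(x)$ be $-2Q$ of the projection of $x$ to this plane. Let $\omega(x)$ be the Kudla-Millson form, normalized by
\[
\omega(x)=dd^c\int_1^\infty e^{-2\pi\rho R(x)}\frac{d\rho}\rho+\delta_{\{R(x)=0\}},
\]
see \cite{Ku}. For $x=(x_1,x_2,x_3)\in B_E\otimes\R$ we have the following forms on $\Hh^3\times\Hh^3$:
\[
\omega(x)=\bigwedge_j\omega(x_j),\qquad
\nu(x)=\sum_je^{-2\pi R(x_j)}\bigwedge_{k\ne j}\omega(x_k),\qquad
\xi(x)=\int_1^\infty\nu(\sqrt\rho\,x)\frac{d\rho}\rho .
\]
They satisfy
\begin{equation}\label{trans}
\rho\frac{d}{d\rho}\,\omega(\sqrt\rho\,x)=-dd^c\nu(\sqrt\rho\,x).
\end{equation}
The restriction of $\xi(x)$ to the diagonal $\Hh\times\Hh$ is the Green form of Garcia and Sankaran \cite{GS}. It is smooth if $T(x)$ is nonsingular. On $(Y\times Y)(\C)$ put
\[
\omega_a=\sum_\gamma f_a(g_1^{-1}\gamma g_2)\,\omega(\gamma_a).
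\]
The sum is over those $\gamma\in G(\Q)$ which have a lift $\gamma_a\in B_E\otimes\R$ of norm $a_\infty$. Define $\nu_a$ and $\xi_a$ in the same way, and put
\[
D_\infty(f_a)=\frac12\int_{(\Delta\times\Delta)(\C)}\xi_a,\qquad D=D_\infty+\sum_{p\notin S}D_p .
\]

Let $\M$ be the Shimura surface of the group $\mathrm{GSpin}(B,Q)=\{(b_1,b_2)\in B^\times\times B^\times;\ Q(b_1)=Q(b_2)\}$, with small level at $S$, and let $e(\M)$ be its Euler number. It is an \'etale cover of a union of components of $X\times X$. Its special endomorphisms are the $B$-linear homomorphisms $A_2\to A_1$. We regard fundamental matrices as elements of $\Sym^2_\Q E$. Multiplication $\Sym^2_\Q E\to E$ then sends $T(x)$ to $Q(x)$.

Let $T$ be nonsingular and $z\in\A_E^\times$. Consider the special cycle of triples $x$ of special endomorphisms with $T(x)=T$, weighted by $\varphi(z_fx)$. At $p\notin S$ it is finite and supersingular \cite{GK}. Let $\adeg(T,z)$ be the sum over $p\notin S$ of its lengths times $\log p$, plus one half of the integral over $\M(\C)$ of the correspondingly weighted sum of the forms $\xi(z_\infty x)$.

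\begin{Lem}\label{surf}
We have
\[
D(f_a)=\frac{16}{2^c\,e(\M)}\sum_n\ \sum_{T\mapsto n}\adeg(T,z_n).
\]
Here $n$ runs over representatives of the finitely many classes in $E^\times/E^{\times2}$ for which $a\in nz_n^2\widehat\OO_E^\times$ with some $z_n\in\A_E^\times$.
\end{Lem}
\begin{proof}
We have $\Delta\times\Delta=16[X\times X]/e(X\times X)$. The group $\prod_{p\in S}\OO_{B,p}^\times$ permutes the geometric components of $X$ transitively, and $f_a$ is right invariant under it. So we may replace $\Delta\times\Delta$ by $16[\M]/e(\M)$. Now
\[
\Hom_{\OO_B\otimes\OO_E}(A_2\otimes\OO_E,A_1\otimes\OO_E)=\Hom_{\OO_B}(A_2,A_1)\otimes\OO_E .
\]
Thus an isogeny $x$ is a triple of special endomorphisms. If its weight is not zero, then $T(x)$ is nonsingular by regularity. Each class of $x$ modulo $E^\times$ determines $n$ and has $|\mu_2(E)|=2^c$ representatives of norm $n$, whose weight is $\varphi(z_{n,f}x)$. The same count applies at $\infty$, where $\gamma_a=z_{n,\infty}x$.
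\end{proof}

Fix two different primes $q,q'$ as in section 1. In the next two propositions, $t_1$ and $t_2$ are multiples of $\tau_q\tau_{q'}$, and $t=t_1t_2$.

\begin{Pro}\label{good}
For $p\notin S$ and $a_\infty\gg0$ we have $\langle t_1f_a\Delta,t_2\Delta\rangle_p=D_p(tf_a)$.
\end{Pro}
\begin{proof}
Let $\tau$ be one of $\tau_q,\tau_{q'}$ which is prime to $p$. The left hand side equals $\langle(t/\tau)f_a\Delta,\tau\Delta\rangle_p$. Write $(t/\tau)f_a$ as a linear combination of operators $f_b$. Since $\tau$ acts on $\mathcal Y$ by finite \'etale correspondences, $D_p(\tau f_b)/\log p$ is the weighted length of the pullback of $\mathcal Z_b$ to $\tau\Delta\times\Delta$.

By Grothendieck-Messing theory, $\mathcal Z_b$ is locally defined in $\mathcal Y\times\mathcal Y$ by three equations. Its pullback to each of the regular three-dimensional schemes which make up $\tau\Delta\times\Delta$ is finite. Near these points the equations therefore form a regular sequence, both before and after pullback, and no higher Tor groups occur. So the length is the intersection number of $\tau\Delta\times\Delta$ with the four-dimensional part of $\mathcal Z_b$. By the projection formula, this is the intersection number on $\mathcal Y$ of extensions of $f_b\Delta$ and $\tau\Delta$. Summing over $b$ gives the claim.
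\end{proof}

\begin{Pro}\label{arch}
Let $g_t$ be a Green form with $dd^cg_t+\delta_{t\Delta}=0$. Then
\[
D_\infty(tf_a)+\frac12\int_{(Y\times\Delta)(\C)}\mathrm{pr}_1^*g_t\wedge\omega_a=
\begin{cases}\langle t_1f_a\Delta,t_2\Delta\rangle_\infty&\text{if $a_\infty\gg0$},\\0&\text{otherwise.}\end{cases}
\]
\end{Pro}
\begin{proof}
For $\rho\ge1$ let $J(\rho)$ be the integral in the statement, with $a_\infty$ replaced by $\rho a_\infty$. By \eqref{trans},
\[
\rho J'(\rho)=\int_{(t\Delta\times\Delta)(\C)}\nu_{\rho a},\qquad\text{hence}\qquad \lim_{\rho\to\infty}J(\rho)-J(1)=2D_\infty(tf_a).
\]
If $x_j$ has negative norm, then $R(x_j)\geq2|Q(x_j)|$. So the limit is zero unless $a_\infty\gg0$. If $a_\infty\gg0$, then $\omega_{\rho a}$ tends to the current of integration over the correspondence $f_a$, and it tends to zero exponentially away from its support. This correspondence is \'etale over the second factor. So the push-forward of $\omega_{\rho a}|_{Y\times\Delta}$ to $Y$ tends in the same way to $\delta_{f_a\Delta}$. The form $g_t$ is integrable, and it is smooth near $f_a\Delta$. The limit is therefore $\int_{f_a\Delta}g_t=2\langle t_1f_a\Delta,t_2\Delta\rangle_\infty$.
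\end{proof}

\section{The connection to Eisenstein series and $L$-functions}

In this section we construct an automorphic form with Fourier coefficients $D(f_a)$, and we compute its component in $\Pi$. We write
\[
d(a)=\begin{pmatrix}a&\\&1\end{pmatrix},\quad m(z)=\begin{pmatrix}z&\\&z^{-1}\end{pmatrix},\quad
n(b)=\begin{pmatrix}1&b\\&1\end{pmatrix},\quad w=\begin{pmatrix}&-1\\1&\end{pmatrix},
\]
and $\ee(a)=|a|\,e^{-2\pi\tr a_\infty}$ for $a\in\A_E^\times$. Let $N$ be the group of the $n(b)$.

The form $\tr_{E/\Q}\circ\det$ on $E^2$ embeds $\mathbf G=\{g\in\GL_2(E);\ \det g\in\Q^\times\}$ into $\mathrm{GSp}_6$. We use the principal series of $\mathrm{GSp}_6$ induced from the character $|\det A|^{2s+2}|\mathrm{sim}|^{-3s-3}$ of the Siegel parabolic, where $A$ is the upper left block. Via the Weil representation $r$, the function $\varphi_p$ defines a section $\Phi_p(g,0)=r(g)\varphi_p(0)$. At $\infty$ we do the same with the Gaussian of the \emph{definite} quaternion algebra. We denote by $\epsilon_v=\pm1$ the invariant of the algebra used at $v$, so that $\prod_v\epsilon_v=-1$.

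For $v\notin S$ let $\Phi_v(s)$ be the standard extension. For $p\in S$, the section $\Phi_p(0)$ vanishes outside the open Bruhat cell, since its values there are integrals of $\varphi_p$ over linearly dependent triples. We extend it to the section $\Phi_p(s)$ which is supported in the open cell and is given there by a function on $\Sym_3(\Q_p)$ independent of $s$. Let $\Ei(g,s)$ be the Eisenstein series of $\otimes\Phi_v$. It is incoherent and vanishes at $s=0$, see \cite{Ku}. Let $\Ei'$ be its derivative at $s=0$. By the invariance properties of $\varphi$, the series is right invariant under $m(\widehat\OO_E^\times)$ and $d(\widehat\Z^\times)$.

\begin{Pro}\label{asw}
Let $z\in\A_E^\times$, and let $T\in\Sym^2_\Q E$ have image $n\in E$. Then $\Ei'_T(m(z))=0$ unless $T$ is nonsingular and $n\in E^\times$, and in that case
\[
\Ei'_T(m(z))=-\frac{8}{e(\M)}\,\ee(nz^2)\,\adeg(T,z).
\]
\end{Pro}
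\begin{proof}
Only the open cell contributes at $m(z)$, so each coefficient is a product of local Whittaker integrals $W_{T,v}$. For $p\in S$, the factor is a power of $|z_p|$ times a multiple of the integral of $\varphi_p(z_px)$ over $T(x)=T$. If this set does not meet the support, the factor vanishes for all $s$, and the special cycle and the Green form vanish too. This proves the first claim.

In the remaining cases $T$ is represented by $B_p$ for all $p\in S$. Then some factor outside $S$ vanishes at $s=0$, so $\Ei'_T$ is the same as for the standard section. The formula is now the arithmetic Siegel-Weil formula at a good prime or at $\infty$. We recall these results in order to fix the constant. Note that our $s$ is half of the variable used in \cite{Ku}.

Suppose that $T$ is positive definite. Both sides vanish unless there is exactly one prime $p$ at which $B_p$ does not represent $T$. By \cite{GK} and Kitaoka's formula for the density (see \cite[sections 1.1, 1.2]{LZ}), the points of the cycle have a common length $l(T)$, and
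\[
W'_{T,p}(0)=2(1-p^{-2})^2\,l(T)\log p .
\]
Here we have normalized $z_p$ to be a unit. The Whittaker integral of the maximal order of the division algebra is $-2(p+1)^2p^{-4}$. So $\Ei'_T$ is $-(p-1)^2l(T)\log p$ times a coefficient of a coherent Eisenstein series. By the Siegel-Weil formula, this coefficient is $2\ee(nz^2)$ times the average weighted number of triples $x$ at a supersingular point of $\M$. There are $(p-1)^2e(\M)/4$ such points. This gives the formula.

Suppose that $T$ is not positive definite. By the main theorem of \cite{GS} (see also \cite{BY}), the derivative with respect to $2s$ is $-2\ee(nz^2)\adeg(T,z)$ divided by the self-intersection number of the tautological line bundle of $\M$. This number is $e(\M)/2$.
\end{proof}

We now pass from $\SL_2(\A_E)$ to $\PGL_2(\A_E)$. Let $\Ei^\sharp$ be the function on $\PGL_2(\A_E)$ with $\Ei^\sharp(g\,d(k))=\Ei'(g)$ for $g\in\SL_2(\A_E)$ and $k\in\widehat\OO_E^\times$, and which is zero outside the open subgroup formed by these elements. The locally finite sum
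\[
\Psi(g)=\sum_{n\in E^\times/E^{\times2}}\Ei^\sharp(d(n)^{-1}g)
\]
is a smooth automorphic function of weight $(2,2,2)$ and of moderate growth, unramified outside $S$. On the Borel subgroup, its Fourier expansion has only terms indexed by $E^\times$. Its Whittaker function at $d(a)$ is $\sum_n\sum_{T\mapsto n}\Ei'_T(m(z_n))$. By Proposition \ref{asw}, Lemma \ref{surf} and \eqref{rec}, we get for all $t\in\T\otimes\C$
\begin{equation}\label{coef}
W_{t\Psi}(d(a))=-2^{c-1}\,\ee(a)\,D(tf_a).
\end{equation}

Next we recall the local integrals of Piatetski-Shapiro and Rallis \cite{PR}. Let $N_0\subset N$ be defined by $\tr b=0$. Choose a basis of $\OO_E$ beginning with $1$, and let $w_1\in\mathrm{Sp}_6(\Z)$ be the Weyl element belonging to the first basis vector. For $W$ in the Whittaker model of $\Pi_v$ put
\[
Z_v(s,W)=\int_{\Q_v^\times N_0(\Q_v)\backslash\mathbf G(\Q_v)}\Phi_v(w_1g,s)\,\overline{W(g)}\,dg .
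\]
This converges near $s=0$. Define
\[
\kappa_p(a)=|a|\,\alpha_p(f_{a,p})\quad(p\in S),\qquad
\kappa_\infty(a)=\begin{cases}(2\pi)^8|a|e^{-2\pi\tr a}&\text{if $a\gg0$},\\0&\text{otherwise.}\end{cases}
\]
These functions belong to the Kirillov models of the $\Pi_v$.

\begin{Lem}\label{zeta}
Let $v\in S\cup\{\infty\}$, and let $W$ be invariant under $d(\OO_{E,v}^\times)$, resp.\ of weight $(2,2,2)$. Then
\[
Z_v(0,W)=\epsilon_v\int_{E_v^\times}\kappa_v(a)\,\overline{W(d(a))}\,d^\times a .
\]
\end{Lem}
\begin{proof}
For $v=\infty$, the groups $H$ and $G$ are here replaced by their compact forms, and $\Pi^B_v$ by the trivial representation. Put
\[
\mathcal L(\varphi_v,W)=\int_{N\backslash\SL_2(E_v)}r(g)\varphi_v(1)\,\overline{W(g)}\,dg,\qquad
\phi(x)=\varphi_v(x)\,|Q(x)|\,\overline{W(d(Q(x)))}.
\]
An element $h$ of $B_{E,v}^\times$ acts on the pairs $(\varphi_v,W)$ through the Weil representation for similitudes, and this action translates $\phi$ by $h$, up to the center. We have $\Phi_v(w_1g,0)=\epsilon_v\int_{B_v}r(g)\varphi_v(x\otimes1)\,dx$. Integration over $N_0\backslash N$ restricts $x$ to norm one. Together with the integration over the similitude factor this gives
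\[
Z_v(0,W)=\epsilon_v\int_{H(\Q_v)}\mathcal L\big(h\cdot(\varphi_v,W)\big)\,dh .
\]
This identity, including the convergence, is \cite[Proposition 5.1]{I}. The integral of $\phi$ over the center is $\int|a|\,\overline{W(d(a))}\,f_{a,v}\,d^\times a$. Here $f_{a,\infty}$ is the constant $e^{-2\pi\tr a}$ for $a\gg0$, and each of the four compact factors of $H\times G$ has volume $4\pi^2$. So it remains to prove the following.

\smallskip
\textbf{Claim.} $\mathcal L(\varphi_v,W)=\tr\Pi_v^B(\phi)$.
\smallskip

We can treat each factor $k$ of $E_v$ separately. If $k=\R$, we may take $W(d(a))=ae^{-2\pi a}$. The two sides are then
\[
\int_\R\frac{db}{1+b^2}\int_0^\infty e^{-4\pi y}\,dy=\frac14\qquad\text{and}\qquad\int e^{-4\pi Q(x)}\,dx=\frac14 .
\]

Let $k$ be $p$-adic. We allow any $W$ and any $\varphi_v$ supported on invertible elements. Since $\mathcal L$ is invariant under $N$, it depends only on $\phi$. So it is a distribution on $B_k^\times$, invariant under conjugation. By the local Shimizu correspondence (\cite{Wa}, \cite[section 3]{I}) it factors through $\phi\mapsto\Pi^B_k(\phi)$. Hence it is a multiple of the character, and we only have to determine the factor.

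There is a locally constant function $j$ on $k^\times$ such that $w$ acts on compactly supported Kirillov functions by $w\kappa(a)=\int j(ab)\kappa(b)\,d^\times b$, see \cite{So}. We may assume that $W(d(\cdot))$ has compact support. Write $g=m(z)wn(b)$, with measure $|z|^{-2}d^\times z\,db$. Fourier inversion in $b$ gives
\begin{equation}\label{bessel}
\mathcal L=\epsilon(B_k)\int_{k^\times}\int_{B_k^\times}\phi(x)\,\psi(z\tr x)\,j(z^2Q(x))\,d^\times x\,d^\times z .
\end{equation}

Suppose that $B_k$ is split. The element $x=n(b_1)d(y)wn(b_2)$ has trace $b_1+b_2$ and determinant $y$. It acts on the Kirillov model by the kernel $\psi(ab_1)j(aa'y)\psi(a'b_2)$. Choose $\phi$ such that its integral over the center is $\phi_1(b_1)\phi_0(y)\phi_2(b_2)$, where $\phi_0$, $\hat\phi_1$ and $\hat\phi_2$ have compact support in $k^\times$. Then $\Pi_k(\phi)$ has a locally constant kernel with compact support in $k^\times\times k^\times$. Its trace is the integral of the kernel over the diagonal, and this is exactly \eqref{bessel}. It is nonzero for suitable choices, so the factor is $1$.

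Suppose that $B_k$ is not split. Take $\phi$ supported on noncentral elements. Choose a function on $\GL_2(k)$ for which the push-forward of the associated measure under $(\tr,Q)$ is the same as for $\phi$. Passing to this function changes the sign of \eqref{bessel}. It also changes the sign of the trace, by the character identity of Jacquet and Langlands. So the factor is again $1$.
\end{proof}

\begin{Pro}\label{spec}
Let $\Psi_\Pi$ be the orthogonal projection of $\Psi$ to $\Pi$. If $a_\infty\gg0$ and $a$ is a unit at the finite places outside $S$, then
\[
W_{\Psi_\Pi}(d(a))=-\frac12\,\ee(a)\,\frac{(2\pi)^8\,(L^S)'(\frac12,\Pi,\As)}{\zeta^S(2)^2\,L^S(1,\Pi,\Ad)}\prod_{p\in S}\alpha_p(f_{a,p}).
\]
\end{Pro}
\begin{proof}
It suffices to pair $\Psi$ with forms $\phi\in\Pi$ of weight $(2,2,2)$ which are invariant under $d(\widehat\OO_E^\times)$ and spherical outside $S$. Let $\otimes W_v$ be the Whittaker function of such a form, with $W_p(1)=1$ for $p\notin S$. Our local measures multiply to the Tamagawa measures. Square brackets will denote adelic quotients.

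By unfolding, $(\Psi,\phi)$ is a constant times $\int_{[\SL_2(E)]}\Ei'\bar\phi$. Replacing $\Ei'$ and $\phi$ by $1$, we see that the constant is the volume $2^c$ of $[\PGL_2(E)]$, times the ratio of the orders of the kernel and the cokernel of
\[
E^\times/E^{\times2}\longrightarrow\A_E^\times/\A_E^{\times2}\widehat\OO_E^\times .
\]
The ratio is $1$, because $\OO_E^\times/\OO_E^{\times2}$ and the group of signs both have order $8$, and the $2$-torsion of the class group has the same order as its quotient by squares. Further, the integral over $[\SL_2(E)]$ is the mean value over $[\mathbf G/\mathbb G_m]$, which has volume $2$. By \cite{PR}, the integral of $\Ei(g,s)\bar\phi(g)$ over the latter space is
\[
\frac{L^S(s+\frac12,\Pi,\As)}{\zeta_E^S(2)\,\zeta^S(2s+2)\,\zeta^S(4s+2)}\prod_{v\in S\cup\{\infty\}}Z_v(s,W_v).
\]
The factor $\zeta_E^S(2)^{-1}$ is the volume of the maximal compact subgroup outside $S$. Since $L^S(\frac12,\Pi,\As)=0$, Lemma \ref{zeta} gives
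\[
(\Psi,\phi)=-2^{c-1}\frac{(L^S)'(\frac12,\Pi,\As)}{\zeta_E^S(2)\,\zeta^S(2)^2}\prod_{v\in S\cup\{\infty\}}\int\kappa_v(a)\overline{W_v(d(a))}\,d^\times a .
\]
Let $\phi_0\in\Pi$ be the form with Kirillov functions $\kappa_v$ at $S$ and $\infty$, normalized and spherical elsewhere. The Rankin-Selberg formula for the Petersson product (see \cite{Wa}) reads
\[
(\phi_0,\phi)=2^c\,\frac{L^S(1,\Pi,\Ad)}{\zeta_E^S(2)}\prod_{v\in S\cup\{\infty\}}\int\kappa_v(a)\overline{W_v(d(a))}\,d^\times a .
\]
So $\Psi_\Pi$ is the asserted multiple of $\phi_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $t_1$ and $t_2$ be multiples of $\tau_q\tau_{q'}\prod_{p\in S}t_p$, with $t_p$ as in Corollary \ref{bad}, and put $t=t_1t_2$.

Consider the Weil representation of $\GL_2(\A_E)$ on functions of $(x,u)\in(B_E\otimes\A)\times\A_E^\times$, see \cite{Wa} and \cite[sections 2.1, 4.1]{YZZ1}. At the finite places take the function $\varphi(x)1_{\widehat\OO_E^\times}(u)$. At infinity take the form $e^{-2\pi\tr(uQ(x))}\omega(\sqrt u\,x)$ for $u\gg0$, and zero for other $u$. This form has weight $(2,2,2)$ by \cite{KM}. The associated theta series, averaged over the center, is an automorphic function $\theta$ on $\PGL_2(\A_E)$ with values in the smooth forms on $(Y\times Y)(\C)$. Its Whittaker function at $d(a)$ is $\ee(a)\omega_a$. On the Borel subgroup it has no degenerate Fourier coefficients, since $\varphi_p$ is supported on invertible elements for $p\in S$. Put
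\[
\Theta=\int_{(Y\times\Delta)(\C)}\mathrm{pr}_1^*g_t\wedge\theta .
\]

The function $\Theta$ is orthogonal to $\Pi$. Indeed, let $\phi\in\Pi$ be spherical outside $S$. By \eqref{rec}, the form $(\theta,\phi)$ is an eigenvector of $\T$ with character $\lambda$ in the second variable. By strong multiplicity one, its coefficients lie in $\Pi^B$ as functions of that variable. Its integral along $\Delta$ therefore vanishes by (P).

Now let $\Xi=t\Psi-2^{c-2}\Theta$. Combining \eqref{coef} with Corollary \ref{bad} and Propositions \ref{good} and \ref{arch}, we find
\begin{equation}\label{final}
W_\Xi(d(a))=\begin{cases}-2^{c-1}\,\ee(a)\,\langle t_1f_a\Delta,t_2\Delta\rangle&\text{if $a_\infty\gg0$},\\0&\text{otherwise.}\end{cases}
\end{equation}
The height does not depend on $a_\infty$. So the lowering operators annihilate $\Xi$ at all points whose components at $S$ are upper triangular. By weak approximation they annihilate it everywhere. Hence $\Xi$ is a holomorphic Hilbert modular form of weight $(2,2,2)$, of a level which depends only on $\varphi$.

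These forms make up a finite-dimensional space. Choose $t_3\in\T\otimes\C$ with $\lambda(t_3)=1$ which acts on this space as the projection to $\Pi$. Then $t_3\Xi=\lambda(t)\Psi_\Pi$. By \eqref{rec}, the Whittaker function of $t_3\Xi$ is given by \eqref{final}, with $t_1$ replaced by $t_3t_1$. We compare this with Proposition \ref{spec} and sum over those $a$ for which the $f_a$ add up to $f$. This proves the theorem with $t_0=t_3\tau_q\tau_{q'}\prod_{p\in S}t_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chow}]
Let $p\in S$. We first note that $\alpha_p\neq0$. The local integral of \cite{PR} does not vanish identically at $s=0$, and the principal series at $s=0$ is spanned by the sections coming from the two quaternion algebras over $\Q_p$. By \cite[Proposition 5.1]{I}, the form
\[
\mathcal P(v,v')=\int_{H(\Q_p)}(hv,v')\,dh
\]
is nonzero for one of these algebras. Only one of them admits an invariant linear form, and this form is unique up to a scalar \cite{Pr}, \cite{Ga}. By our assumption this algebra is $B_p$.

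Next we show that $\alpha_p$ is nonzero on the regular set, by the argument of Ichino and Zhang \cite{IZ}. Choose $v,v'$ with $\mathcal P(v,v')\ne0$. By the uniqueness, the form $\mathcal P$ has rank one. Summing over an orthonormal basis $\{e\}$, we get for every $f_p$
\[
\mathcal P(v,v')\,\alpha_p(f_p)=\sum_e\mathcal P(v,e)\,\mathcal P(f_pe,v')=\int_{H\times H}\int_Gf_p(g)\,(h_1gh_2v,v')\,dg\,dh_1\,dh_2 .
\]
The last integral converges absolutely. Indeed, the matrix coefficient is bounded by a multiple of Harish-Chandra's spherical function, which is integrable over $H(\Q_p)$ and satisfies the functional equation of spherical functions. So $\alpha_p$ is given by a locally integrable function. The set of nonregular elements has measure zero. Hence there is $f_p$ with regular support and $\alpha_p(f_p)\neq0$.

The Euler factors at $S$ and $\infty$ are finite and nonzero at $s=\frac12$, so $(L^S)'(\frac12,\Pi,\As)\ne0$. Let $K_S$ be so small that $f$ is bi-invariant under it. Suppose that $t\Delta_K$ were rationally equivalent to zero for some $t\in\T\setminus\m$. Then $\langle t_0f\Delta,tt_0\Delta\rangle=0$, which contradicts Theorem \ref{main}. So $\Delta_K$ is nonzero in the localization. In particular, the homologically trivial cycle $\tau_q\Delta_K$ has infinite order.
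\end{proof}

\end{document}
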